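\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\bB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\dD}{{\mathcal D}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\qu}{/\kern-.7ex/}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}

\title{A Hilbert--Mumford criterion for arbitrary good quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a connected reductive group $G$ with maximal torus $T$ act on a
complex variety $X$. Let $U\subset X$ be an open set which has a good
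quotient by $T$ and is maximal for saturated inclusion. We prove that
$$W(U)=\bigcap_{g\in G}g\cdot U$$
is open and has a good quotient by $G$, as conjectured by
Bia{\l}ynicki-Birula. We also prove that $W(U)\qu G$ is complete if
$U\qu T$ is complete and $U$ is invariant under the normalizer of $T$.
No projectivity or smoothness is assumed, and $U$ need not come from a
line bundle or a moment map. Following Mundet i Riera's treatment of
maximal weights, we transfer the stability condition to the boundary at
infinity of the symmetric space of $G$. Completeness follows from an
index count in the Bruhat--Tits building, which replaces the
minimization of a convex function.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive complex algebraic group, let $T\subset
G$ be a maximal torus, and let $N$ be the normalizer of $T$. Suppose that
$G$ acts on a complex variety $X$. Varieties are irreducible and
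separated, but they need not be normal, complete or quasiprojective. Let
$H$ be $G$ or $T$. An $H$-invariant open set $U\subset X$ is called
\emph{$H$-good} if it has a good quotient, that is, an affine invariant
morphism $q:U\to U\qu H$ onto a separated algebraic space whose structure
sheaf is $(q_*\mathcal O_U)^H$. An open subset of $U$ is
\emph{$H$-saturated} if it is a union of fibers of $q$, and it is then
$H$-good as well. So, in order to know all good sets, it suffices to know
the \emph{$H$-maximal} ones: those which are not saturated in any larger
$H$-good set. For instance, a nonempty good set with complete quotient is
maximal.

The best known good sets are the semistable loci of linearized ample line
bundles on projective varieties \cite{MFK}. For these, the
Hilbert--Mumford criterion reduces everything to the torus: if $U$ is the
semistable locus for $T$, then the semistable locus for $G$ is
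$$W(U)=\bigcap_{g\in G}g\cdot U.$$
Many good sets do not come from a line bundle. They are much easier to
construct for $T$ than for $G$, so one would like the same reduction to
be available for them.

\begin{question}
\label{question}
Let $U$ be $T$-maximal and $N$-invariant. Is $W(U)$ open and $G$-good? If
$U\qu T$ is complete, is $W(U)\qu G$ complete?
\end{question}

The question goes back to Bia{\l}ynicki-Birula and \'Swi\k{e}cicka
\cite{BS3}. A positive answer to its first part, for complete $X$, is
Conjecture 12.1 in the survey \cite{BB}; see also the introduction of
\cite{H1}.

Bia{\l}ynicki-Birula and \'Swi\k{e}cicka treated the sets defined by
generalized moment functions \cite{BS1}, the case $U=X$ \cite{BS2}, and
complete quotients for $G=\SL(2,\CC)$ \cite{BS3}. For general $G$, the
strongest results that we know of are due to Hausen. In \cite{H1} he
proves the variant of the conjecture in which $X$ is $\mathbb
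Q$-factorial and one only allows quotients which embed in a toric
variety. In \cite{H2} he proves a Hilbert--Mumford theorem for semistable
loci of Weil divisors. In both papers the hypotheses make it possible to
describe $U$ by means of divisors, and such a description is not
available in general.

An elementary example shows what kind of sets one has to deal with. Let
$G=\SL(2,\CC)$ act diagonally on $X=(\PP^1)^7$, and label the factors by
the points of the Fano plane. Call a set of labels \emph{large} if it
contains a line. Given any set of labels, either it or its complement is
large, but not both. Let $U$ consist of the tuples $x$ for which neither
$\{i\mid x_i=0\}$ nor $\{i\mid x_i=\infty\}$ is large. Then:
\begin{itemize}
\item $U$ is $N$-invariant, and it has a complete geometric quotient by
$T$, since it is a sectional set in the sense of \cite{BSo};
\item $W(U)$ consists of the tuples in which no three points labelled by
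a line coincide;
\item $W(U)$ is not the semistable locus for any positive weights
$c_1,\dots,c_7$. Each line would have to carry more than half of $\sum
c_i$, and adding over the seven lines would give $3>7/2$.
\end{itemize}
So there is in general no numerical function to work with.

Our approach is modelled on Mundet i Riera's paper \cite{M} on
Hamiltonian actions on Kaehler manifolds. Let $K\subset G$ be a maximal
compact subgroup. The main idea in \cite{M} is that the maximal weight of
a point $x$ along a geodesic ray in $K\backslash G$ depends only on the
endpoint of the ray. Stability thus becomes a $G$-equivariant condition
on the boundary $\partial_\infty(K\backslash G)$, and the borderline
cases are governed by pairs of boundary points joined by a geodesic. This
point of view remains meaningful when there are no weights. The Weyl
chambers in $\partial_\infty(K\backslash G)$ correspond to the Borel
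subgroups of $G$. The condition $x\in U$ refers to the flat defined by
$T$. If $B\supset T$ is a Borel subgroup, the weaker condition $x\in
B\cdot U$ refers only to the chamber $B$, and we use it as a substitute
for the nonnegativity of the maximal weights on that chamber. This leads
to the open set
\begin{equation}
\label{eq:hull}
\wh U=\bigcap_{B\supset T}B\cdot U,
\end{equation}
where $B$ runs over the finitely many Borel subgroups containing $T$.

Our main result answers both parts of Question \ref{question}
affirmatively.

\begin{theorem}
\label{thm:main}
Let $U\subset X$ be a $T$-good set.
\begin{enumerate}
\item The set $\wh U$ is $T$-good, and $U$ is $T$-saturated in it. In
particular, $U=\wh U$ if $U$ is $T$-maximal.
\item If $U$ is $T$-maximal, then $W(U)$ is open and $G$-good. If $U$ is
also $N$-invariant, then $W(U)$ is $T$-saturated in $U$.
\item Every $G$-maximal subset of $X$ is of the form $W(U')$ for some
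$T$-maximal set $U'$.
\item If $U$ is $N$-invariant and $U\qu T$ is complete, then $W(U)\qu G$
is complete.
\end{enumerate}
\end{theorem}

As in the classical theory, $W(U)$ may be empty. Statement (2) contains
the conjecture, and shows that it holds without assuming that $X$ is
complete or that $U$ is $N$-invariant.

Maximality cannot be dropped from (2). Let $G=\SL(2,\CC)$ act on
$X=G\times\CC$ by left multiplication on the first factor, and let $U$ be
the complement of the closed set
$N\cdot\{(\left(\begin{smallmatrix}1&c\\0&1\end{smallmatrix}\right),s)\mid
cs=1\}$. Then $U$ is $T$-good and $W(U)=G\times\{0\}$. Nor can
$N$-invariance be dropped from (4). Let $U\subset(\PP^1)^4$ consist of
the tuples with at most two entries equal to $0$ and at most one equal to
$\infty$. Then $U\qu T$ is projective, whereas $W(U)\qu G$ is $\PP^1$
minus three points.

The proof of (1) uses the valuative criteria of Alper, Halpern-Leistner
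and Heinloth \cite{AHH}, and (2) and (3) follow quickly from it.
Statement (4) is a semistable reduction theorem and takes more work. When
$U$ comes from a line bundle, semistable models are the minima of a
convex function on the Bruhat--Tits building (see \cite{Bu}). We have no
such function, but we can still say where its minima on each flat
polytope ought to be. A count with Euler characteristics then produces a
point which is a minimum in all directions. This is a discrete
counterpart of the index argument which is used in \cite{M}, instead of
minimization, to find a zero of the moment map.

Section \ref{s:good} collects known facts on good quotients. In Section
\ref{s:chambers} we study the sets $B\cdot U$. Theorem \ref{thm:main} is
proved in Section \ref{s:proof}, except for the semistable reduction
statement, Lemma \ref{lemma:reduction}, which occupies Section
\ref{s:building}.

\section{Good quotients and one parameter subgroups}
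\label{s:good}

\subsection{Parabolic subgroups}
Let $\Lambda$ be the lattice of one parameter subgroups of $T$. Given
$\lambda\in\Lambda$, we denote by $P_\lambda$ the parabolic subgroup of
those $p\in G$ for which $\lambda(s)p\lambda(s)^{-1}$ has a limit as
$s\to0$. The groups $P_\lambda$ and $P_{-\lambda}$ are the stabilizers of
the two ends of a geodesic in $K\backslash G$. Their intersection is the
centralizer $L$ of $\lambda$, which is connected. We write $p\mapsto\ov
p$ for both projections $P_{\pm\lambda}\to L$.

If $B\supset T$ is a Borel subgroup, then $B_L=B\cap L$ is a Borel
subgroup of $L$. Its preimages $B^+\subset P_\lambda$ and $B^-\subset
P_{-\lambda}$ are Borel subgroups of $G$ containing $T$.

\subsection{Saturated subsets}
\label{ss:saturated}
Let $U'$ be $H$-good. Each fiber of $U'\to U'\qu H$ is affine and
contains a unique closed orbit. This orbit is reached from any point of
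the fiber as a limit along a one parameter subgroup \cite[Theorem
1.4]{K}. Hence an invariant open set $U\subset U'$ is saturated if and
only if the following holds: whenever $y\in U$ has a limit in $U'$ along
a one parameter subgroup of $H$, that limit belongs to $U$.

\subsection{Existence of good quotients}
Let $R$ be a discrete valuation ring containing $\CC$, with uniformizer
$\pi$. Consider the surfaces
$$S_1=\Spec R[s],\qquad S_2=\Spec R[s,u]/(su-\pi).$$
The group $\CC^*$ acts on them by $z\cdot s=zs$ and
$z\cdot(s,u)=(zs,z^{-1}u)$. In both cases $0$ denotes the origin of the
closed fiber. Given $\lambda\in\Lambda$, a morphism from an invariant
open subset of $S_i$ to $X$ is \emph{$\lambda$-equivariant} if it is
equivariant when $\CC^*$ acts on $X$ through $\lambda$.

\begin{theorem}[Alper, Halpern-Leistner, Heinloth]
\label{thm:AHH}
A $T$-invariant open set $U\subset X$ is $T$-good if and only if, for all
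$R$, all $\lambda\in\Lambda$ and $i=1,2$, every $\lambda$-equivariant
morphism $S_i\setminus\{0\}\to U$ extends to a morphism $S_i\to U$.
\end{theorem}

Indeed, by \cite[Theorem A]{AHH} a stack of finite type over $\CC$ with
affine diagonal has a separated good moduli space if and only if it is
$\Theta$-reductive and S-complete. For $[U/T]$ these are the extension
properties for $S_1$ and $S_2$ respectively, because any equivariant
$T$-bundle on $S_i\setminus\{0\}$ is given by an element of $\Lambda$.
Extensions are unique, since $X$ is separated. It follows that a finite
intersection of $T$-good sets is $T$-good.

We call \emph{test points} of $S_1$ the point $s=1$ of the closed fiber
and the point $s=0$ of the generic fiber. The test points of $S_2$ are
the points $(1,0)$ and $(0,1)$ of the closed fiber. An invariant open
subset of $S_i$ which contains both test points contains
$S_i\setminus\{0\}$. So a $\lambda$-equivariant morphism
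$S_i\setminus\{0\}\to X$ takes values in $U$ as soon as it sends the test
points to $U$.

We also need the reduction theorem of \cite{BS2}.

\begin{theorem}[Bia{\l}ynicki-Birula, \'Swi\k{e}cicka]
\label{thm:BS}
A $G$-invariant open subset of $X$ is $G$-good if and only if it is
$T$-good.
\end{theorem}

\section{Stability as a condition on the chambers at infinity}
\label{s:chambers}

Throughout this section $U$ is a $T$-good set. We will often use the
following remark. Let $H\subset G$ be a closed connected subgroup and let
$y$ be a point of $H\cdot U$ with values in a field extension of $\CC$.
Then $h\cdot y\in U$ for all $h$ in a dense Zariski open set of complex
points of $H$.

\subsection{Destabilizing chambers}
Let $B\supset T$ be a Borel subgroup. We identify $B\backslash G$ with
the set of chambers of $\partial_\infty(K\backslash G)$. For $x\in X$
define the closed set
$$Z_B(x)=\{Bg\in B\backslash G\mid g\cdot x\notin B\cdot U\}.$$
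In analogy with the equivariance of maximal weights in \cite{M}, we have
\begin{equation}
\label{eq:equivariance}
Z_B(h\cdot x)=Z_B(x)\cdot h^{-1}\qquad\text{for any }h\in G.
\end{equation}

\begin{lemma}
\label{lemma:open}
A point $x$ belongs to $W(\wh U)$ if and only if $Z_B(x)$ is empty for
all $B\supset T$. The set $W(\wh U)$ is open.
\end{lemma}
\begin{proof}
The first statement is immediate from (\ref{eq:hull}). For each $B$, the
pairs $(x,Bg)$ with $Bg\in Z_B(x)$ form a closed subset of $X\times
B\backslash G$. Its projection to $X$ is closed because $B\backslash G$
is complete.
\end{proof}

\subsection{Asymptotic rays}
In the classical theory, a semistable point has a semistable limit along
$\lambda$ exactly when its maximal weight vanishes. The next lemma says
that this property depends only on the endpoint of the ray.

\begin{lemma}
\label{lemma:asymptotic}
Let $y\in U$ and let $\lambda\in\Lambda$ have centralizer $L$.
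\begin{enumerate}
\item If $y_0=\lim_{s\to0}\lambda(s)\cdot y$ exists in $L\cdot U$, then
$y_0\in U$.
\item If $\lambda(s)p\cdot y$ has a limit in $U$ for some $p\in
P_\lambda$, then $\lambda(s)\cdot y$ has a limit in $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $R=\CC[[\pi]]$. Since $L$ is irreducible, there is an arc $l\in
L(R)$ through the identity whose generic point sends $y_0$ into $U$. The
formula $f(s)=l\lambda(s)\cdot y$ defines a $\lambda$-equivariant
morphism $S_1\to X$ which sends both test points to $U$. By Theorem
\ref{thm:AHH}, $y_0=f(0)\in U$.

(2) If $y_1\in U$ is the limit of $\lambda(s)p\cdot y$, then
$\lambda(s)\cdot y$ converges to $\ov p^{\,-1}\cdot y_1\in L\cdot U$, so
(1) applies.
\end{proof}

\subsection{Geodesically connected points}
We now combine information coming from the two ends of a geodesic.

\begin{lemma}
\label{lemma:two-ends}
Any $\lambda$-equivariant morphism $f:S_2\setminus\{0\}\to\wh U$ extends
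to a morphism $S_2\to X$, and $f(0)\in B_L\cdot U$ for every Borel
subgroup $B\supset T$.
\end{lemma}
\begin{proof}
Fix $B$. Given $b_+\in B^+$ and $b_-\in B^-$, the formula
$$\gamma(s,u)=\bigl(\lambda(s)b_+\lambda(s)^{-1}\bigr)
\bigl(\lambda(u)^{-1}b_-\lambda(u)\bigr)$$
defines a morphism $\gamma:S_2\to G$. We have
$\gamma(zs,z^{-1}u)=\lambda(z)\gamma(s,u)\lambda(z)^{-1}$, so
$\gamma\cdot f$ is $\lambda$-equivariant. Furthermore,
$$\gamma(1,0)=b_+\ov{b_-}\in B^+,\quad
\gamma(0,1)=\ov{b_+}\,b_-\in B^-,\quad
\gamma(0,0)=\ov{b_+}\,\ov{b_-}\in B_L.$$
The first two expressions define surjective maps from $B^+\times B^-$ to
$B^+$ and to $B^-$. By assumption $f(1,0)\in B^+\cdot U$ and $f(0,1)\in
B^-\cdot U$. Hence for a general pair $(b_+,b_-)$ the morphism
$\gamma\cdot f$ sends both test points to $U$. By Theorem \ref{thm:AHH}
it extends to a morphism $f':S_2\to U$. Then $\gamma^{-1}\cdot f'$
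extends $f$, and its value at $0$ lies in $B_L\cdot U$. The extension is
unique, so it does not depend on $B$.
\end{proof}

\begin{lemma}
\label{lemma:fixed}
Let $y$ be a point of $\wh U$ with values in a field $\kappa\supset\CC$.
If $y$ is fixed by $\lambda$, then $y\in B_L\cdot U$ for every Borel
subgroup $B\supset T$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lemma:two-ends} to $R=\kappa[[\pi]]$ and to the constant
morphism with value $y$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{s:proof}

\subsection{Proof of (1)}
We check the conditions of Theorem \ref{thm:AHH} for $\wh U$. The
condition for $S_2$ follows from Lemma \ref{lemma:two-ends}, since
$B_L\cdot U\subset B\cdot U$.

Let $f:S_1\setminus\{0\}\to\wh U$ be $\lambda$-equivariant, and let $y$
and $y_0$ be its values at the test points $s=1$ and $s=0$. Fix a Borel
subgroup $B\supset T$. We have $y\in B^+\cdot U$. The point $y_0$ is
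fixed by $\lambda$, so $y_0\in B_L\cdot U$ by Lemma \ref{lemma:fixed}.
Hence a general $b\in B^+$ satisfies $b\cdot y\in U$ and $\ov b\cdot
y_0\in U$. Let $\gamma(s)=\lambda(s)b\lambda(s)^{-1}$. Then $\gamma\cdot
f$ is $\lambda$-equivariant and sends both test points to $U$, so it
extends to a morphism $S_1\to U$. Therefore $f$ extends to $S_1$, with
$f(0)\in B_L\cdot U$. As $B$ was arbitrary, $f(0)\in\wh U$. This proves
that $\wh U$ is $T$-good.

Suppose that $y\in U$ has a limit $y_0\in\wh U$ along
$\lambda\in\Lambda$. Lemma \ref{lemma:fixed} gives $y_0\in L\cdot U$, and
then Lemma \ref{lemma:asymptotic} gives $y_0\in U$. By Section
\ref{ss:saturated}, $U$ is saturated in $\wh U$.

\subsection{Proofs of (2) and (3)}
To prove (2) we only use that $U$ is $T$-good and $U=\wh U$. Then
$W=W(U)$ is open by Lemma \ref{lemma:open}.

Assume first that $U$ is $N$-invariant. Let $x\in W$ have a limit $x_0\in
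U$ along $\lambda\in\Lambda$. For any $l\in L$, the point $l\cdot x\in U$
has the limit $l\cdot x_0\in L\cdot U$, so $l\cdot x_0\in U$ by Lemma
\ref{lemma:asymptotic}. Thus
\begin{equation}
\label{eq:NL}
NL\cdot x_0\subset U.
\end{equation}
By (\ref{eq:equivariance}), the closed set $Z_B(x_0)$ is invariant under
$\lambda$. If it were nonempty it would contain a fixed point of
$\lambda$. But the fixed points of $\lambda$ in $B\backslash G$ are the
cosets $Bnl$ with $n\in N$ and $l\in L$, and these are excluded by
(\ref{eq:NL}). Hence $x_0\in W$. So $W$ is $T$-saturated in $U$. In
particular it is $T$-good, and by Theorem \ref{thm:BS} it is $G$-good.

In general, let $U_1=\bigcap_{n\in N}n\cdot U$. This is a finite
intersection of $T$-good sets, so it is $T$-good. It is $N$-invariant,
and $\wh{U_1}\subset\bigcap_n n\cdot\wh U=U_1$. Since $W(U_1)=W$, the
previous case shows that $W$ is $G$-good. This proves (2).

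Now let $W$ be any $G$-maximal set. It is $T$-good, and since $X$ is
Noetherian it is $T$-saturated in some $T$-maximal set $U'$. Clearly
$W\subset W(U')$, and $W(U')$ is $G$-good by (2). Suppose that a point of
$W$ has a limit in $W(U')$ along a one parameter subgroup of $G$. After
translating we may assume that the subgroup lies in $T$. The limit then
belongs to $W$, because $W$ is $T$-saturated in $U'$. So $W$ is
$G$-saturated in $W(U')$, and maximality gives $W=W(U')$.

\subsection{Proof of (4)}
We may assume that $U$ is nonempty. Then $U$ is $T$-maximal, so $W=W(U)$
is $G$-good by (2). Let $F_n=\CC((t^{1/n}))$ and $R_n=\CC[[t^{1/n}]]$,
and write $F=F_1$. The following lemma will be proved in Section
\ref{s:building}.

\begin{lemma}
\label{lemma:reduction}
Assume that $U$ is $N$-invariant and that $U\qu T$ is complete. For any
$x\in W(F)$ there exist $n\geq1$ and $g\in G(F_n)$ such that $g\cdot x\in
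W(R_n)$.
\end{lemma}

The union of the fields $F_n$ is algebraically closed. Hence any
$F$-point of $W\qu G$ lifts to $W$ after replacing $t$ by a root. By the
lemma, it extends to an $R_n$-point of $W\qu G$ for some $n$. Since $W\qu
G$ is separated and of finite type over $\CC$, it is complete.

\section{Semistable reduction and an index count in the Bruhat--Tits
building}
\label{s:building}

We keep the hypotheses of Lemma \ref{lemma:reduction} and fix $x\in
W(F)$. Passing to a finite cover of $G$, we assume that $G$ is the
product of a simply connected semisimple group $G'$ and a torus. Let $\ov
F=\bigcup F_n$ and $\ov R=\bigcup R_n$, with the valuation normalized by
$\val(t)=1$.

\subsection{The building}
We recall some standard facts, for which we refer to \cite[\S7.4]{BT} and
\cite{AB}. Let $\bB$ be the extended Bruhat--Tits building of $G(F)$. It
is a complete CAT(0) space. Its standard apartment is
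$E=\Lambda\otimes\RR$, with origin $o$. The stabilizer of $E$ is $N(F)$,
and $t^\lambda=\lambda(t)$ acts on $E$ as the translation by $-\lambda$.
For each root $\alpha$ let $u_\alpha$ be a parametrization of the root
group, taken from a Chevalley system. For $\xi\in F^*$, the points of $E$
fixed by $u_\alpha(\xi)$ form the half-apartment
$\{\alpha+\val(\xi)\geq0\}$.

The walls $\{\alpha=k\}$, $k\in\ZZ$, and their translates divide $\bB$
into cells. We take cells to be closed. They are compact modulo the
directions of the center of $G$. From now on a \emph{chamber} is a cell
of maximal dimension. Any two cells lie in an apartment, and two
apartments meet in an intersection of half-apartments.

For a nonempty set $\Omega\subset E$, let $G_\Omega$ be the group
generated by the elements $u_\alpha(\xi)$, $\xi\in F$, which fix $\Omega$
pointwise. It acts transitively on the apartments containing $\Omega$.

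\subsection{The sets $Q_A$}
By Sumihiro's equivariant Chow lemma and embedding theorem \cite[Theorems
1 and 2]{S}, there are a $G$-module $V$, an invariant locally closed
subvariety $X'\subset\PP(V)$, and a proper surjective equivariant
morphism $\rho:X'\to X$. After replacing $t$ by a root, $x$ lifts to a
point $[v]\in X'(F)$. Let $O\subset\PP(V)$ be the complement of the
closed set $\ov{X'}\setminus\rho^{-1}(U)$. It is open and $N$-invariant.

Write a nonzero vector $w\in V\otimes\ov F$ as $\sum t^qw_{q,\chi}$,
where $w_{q,\chi}\in V$ has weight $\chi$ for $T$. Given $a\in E$, let
$\nu_a(w)$ be the minimum of $q+\chi(a)$ over the nonzero terms. Let
$\ini_a(w)\in V\setminus\{0\}$ be the sum of the coefficients
$w_{q,\chi}$ for which the minimum is attained. For $g\in G(\ov F)$
define
$$Q(g)=\{a\in E\mid[\ini_a(g\cdot v)]\in O\}.$$
If $a$ is rational, then $[\ini_a(w)]$ is the value of $[t^a\cdot w]$ at
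$t=0$. Since $\rho$ is proper, for rational $a$ we have
\begin{equation}
\label{eq:Q}
a\in Q(g)\quad\Longleftrightarrow\quad t^ag\cdot x\in U(\ov R).
\end{equation}

If $\alpha(a)+\val(\xi)\geq0$, then $u_\alpha(\xi)$ preserves $\nu_a$.
Denoting by $\xi_0$ the leading coefficient of $\xi$, we have
\begin{equation}
\label{eq:initial}
\ini_a(u_\alpha(\xi)\cdot w)=
\begin{cases}
\ini_a(w)&\text{if }\alpha(a)+\val(\xi)>0,\\
u_\alpha(\xi_0)\cdot\ini_a(w)&\text{if }\alpha(a)+\val(\xi)=0.
\end{cases}
\end{equation}

\begin{lemma}
\label{lemma:Qg}
For any $g\in G(F)$, the set $Q(g)$ is a nonempty closed convex rational
polyhedron. For any $m\in N(F)$ we have $Q(mg)=m\cdot Q(g)$.
\end{lemma}
\begin{proof}
The function $a\mapsto\ini_a(g\cdot v)$ is constant on the relatively
open pieces of a finite rational polyhedral decomposition of $E$. If $a'$
is close to $a$, then $[\ini_{a'}(g\cdot v)]$ lies in the closure of the
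$T$-orbit of $[\ini_a(g\cdot v)]$. As $O$ is open and $T$-invariant,
$a'\in Q(g)$ then implies $a\in Q(g)$. So $Q(g)$ is closed, and its
rational points are dense in it. The last statement of the lemma now
follows from (\ref{eq:Q}) and the $N$-invariance of $U$.

Let $a,a'\in Q(g)$ be rational. Choose $n$ such that $na,na'\in\Lambda$,
and set $\pi=t^{1/n}$, $\lambda=n(a'-a)$ and $y=t^ag\cdot x$. Both $y$
and $\lambda(\pi)\cdot y$ belong to $U(R_n)$. The formulas
$\lambda(s)\cdot y$ for $s\neq0$ and $\lambda(u)^{-1}\lambda(\pi)\cdot y$
for $u\neq0$ define a $\lambda$-equivariant morphism
$S_2\setminus\{0\}\to U$. It extends to $S_2$ by Theorem \ref{thm:AHH}.
Evaluating at $(s,u)=(\pi^\epsilon,\pi^{1-\epsilon})$ for rational
$\epsilon\in[0,1]$, we get $a+\epsilon(a'-a)\in Q(g)$. Hence $Q(g)$ is
convex.

Since $x\in W(F)$, we have $g\cdot x\in U(F)$. Its image in $U\qu T$
extends to an $R_1$-point, by completeness. A good quotient sends closed
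invariant sets to closed sets, and this remains true after base change.
So the closure of the $T$-orbit of $g\cdot x$ in $U\times_{U\qu T}\Spec
R_1$ meets the closed fiber. Hence some element of $T(\ov F)$ moves
$g\cdot x$ into $U(\ov R)$. Up to a factor in $T(\ov R)$, this element is
$t^a$ for a rational $a$, and then $a\in Q(g)$.
\end{proof}

For an apartment $A=g^{-1}\cdot E$ we set
$$Q_A=g^{-1}\cdot Q(g)\subset A.$$
By the lemma, this does not depend on the choice of $g$. One should think
of $Q_A$ as the set of minima on $A$ of the missing convex function.

\begin{lemma}
\label{lemma:two-apartments}
Let $A,A'$ be apartments. If $Q_A\cap Q_{A'}$ is nonempty, then it is
equal to $Q_A\cap A'$.
\end{lemma}
\begin{proof}
Both sets are rational polyhedra. So it suffices to take rational points
$b'\in Q_A\cap Q_{A'}$ and $b\in Q_A\cap A'$ and to prove that $b\in
Q_{A'}$. Write $A'=g^{-1}\cdot E$, $a=g\cdot b$ and $a'=g\cdot b'$. Then
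$A=(hg)^{-1}\cdot E$ for some $h\in G_{[a',a]}$. We have $a'\in Q(g)$ and
$[a',a]\subset Q(hg)$.

Write $Q(g)\cap[a',a]=[a',e]$, and suppose that $e\neq a$. The point $e$
is rational. Let $\lambda\in\Lambda$ be a positive multiple of $a-e$, and
let $y\in U$ be the value of $t^eg\cdot x$ at $t=0$. For any $w$ and
small $\epsilon>0$ we have
$$[\ini_{e+\epsilon\lambda}(w)]=\lim_{s\to0}\lambda(s)\cdot[\ini_e(w)].$$
Since $\rho$ is proper, it follows that $e+\epsilon\lambda\in Q(g)$ for
small $\epsilon>0$ if and only if $\lambda(s)\cdot y$ has a limit in $U$.
The same applies to $hg$ in place of $g$.

If $u_\alpha(\xi)$ fixes $[a',a]$ and $\alpha(e)+\val(\xi)=0$, then
$\alpha(\lambda)\geq0$. So by (\ref{eq:initial}) the value of $t^ehg\cdot
x$ at $t=0$ is $p\cdot y$ for some $p\in P_\lambda$. Since $[e,a]\subset
Q(hg)$, the point $\lambda(s)p\cdot y$ has a limit in $U$. By Lemma
\ref{lemma:asymptotic} so does $\lambda(s)\cdot y$. This contradicts the
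definition of $e$.
\end{proof}

\subsection{The sets $Q(\Omega)$}
By a \emph{polytope} we mean a nonempty intersection of half-apartments
of some apartment which is a finite union of cells. Every cell is a
polytope. If $\Omega$ is a polytope or an apartment, define
$$Q(\Omega)=\Omega\cap\bigcup_{A\supset\Omega}Q_A,$$
where $A$ runs over the apartments containing $\Omega$. In particular
$Q(A)=Q_A$.

\begin{lemma}
\label{lemma:generic}
For any polytope $\Omega$ there is an apartment $A\supset\Omega$ such
that $Q(\Omega)=\Omega\cap Q_A$. Furthermore, $Q(\Omega)$ is nonempty.
\end{lemma}
\begin{proof}
Replacing $x$ and $v$ by translates, we may assume that $\Omega\subset
E$. Then $Q(\Omega)$ is the union of the sets $\Omega\cap Q(h)$ for $h\in
G_\Omega$.

We first define generic elements of $G_\Omega$. Consider the weights
$\chi$ for which the component $(h\cdot v)_\chi$ is nonzero for some
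$h\in G_\Omega$, and let $m_\chi$ be the least valuation of such a
component. It exists because $G_\Omega$ preserves $\nu_a$ for
$a\in\Omega$. Let $\ell_\chi(h)$ be the coefficient of $t^{m_\chi}$ in
$(h\cdot v)_\chi$. For $a\in E$, let $\ell_a(h)$ be the sum of the
$\ell_\chi(h)$ over the weights which minimize $m_\chi+\chi(a)$. There
are only finitely many different maps $\ell_a$. Let
$$Q^*=\{a\in E\mid \ell_a(h)\neq0\text{ and }[\ell_a(h)]\in O
\text{ for some }h\in G_\Omega\}.$$
Call $h$ \emph{generic} if all $\ell_\chi(h)$ are nonzero and
$[\ell_a(h)]\in O$ for all $a\in Q^*$.

Genericity consists of finitely many Zariski open conditions on the
vector $(\ell_\chi(h))_\chi$. The $j$-th condition is satisfied by some
$h_j\in G_\Omega$. Write $h_j$ as a product of generators
$u_\alpha(\xi)$, and for $z\in\CC$ let $h_j(z)$ be obtained by replacing
each $\xi$ by $z\xi$. The vectors $\ell_\chi(h_1(z_1)\cdots h_k(z_k))$
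depend polynomially on $(z_1,\dots,z_k)\in\CC^k$, and the $j$-th
condition holds at the $j$-th basis vector. Hence generic elements exist.

The equality $\ini_a(h\cdot v)=\ell_a(h)$ holds for all $a$ if $h$ is
generic. It also holds for all $h\in G_\Omega$ if $a\in\Omega$, because
then $\nu_a(h\cdot v)$ does not depend on $h$. Consequently $Q(h)=Q^*$
for generic $h$, and $Q(\Omega)=\Omega\cap Q^*$. This proves the first
statement.

By Lemma \ref{lemma:Qg}, $Q^*$ is closed and nonempty. Fix
$a_0\in\Omega$, and let $a$ be the point of $Q^*$ which is nearest to
$a_0$. Suppose that $a\notin\Omega$. Then there are a root $\alpha$ and
an integer $r$ such that $\alpha\geq r$ on $\Omega$ and $\alpha(a)<r$.
Let $h$ be generic. For all but finitely many $z\in\CC$ the element
$u_\alpha(zt^{-r})h$ is also generic. Fix such a $z\neq0$, and set
$$u_+=u_\alpha(zt^{-r}),\qquad u_-=u_{-\alpha}(-z^{-1}t^r),\qquad
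m=u_-u_+u_-.$$
Then $m\in N(F)$ acts on $E$ as the reflection in the wall
$\{\alpha=r\}$.

Let $g=u_-^{-1}h$, so that $mg=u_-u_+h$. By (\ref{eq:initial}), on the
open half-space $\{\alpha<r\}$ the set $Q(g)$ agrees with $Q(h)=Q^*$, and
$Q(mg)$ agrees with $Q(u_+h)=Q^*$. So $a$ belongs to both $Q(g)$ and
$Q(mg)=m\cdot Q(g)$. By convexity, $Q(g)$ contains the segment from $a$
to its mirror image $m\cdot a$. The part of this segment in
$\{\alpha<r\}$ lies in $Q^*$. Since $Q^*$ is closed, it contains the
midpoint of the segment. But the midpoint is strictly closer to $a_0$
than $a$ is, a contradiction. Hence $a\in\Omega\cap Q^*=Q(\Omega)$.
\end{proof}

\begin{lemma}
\label{lemma:restriction}
Let $\Omega$ be a polytope contained in a polytope or apartment
$\Omega'$.
\begin{enumerate}
\item We have $Q(\Omega')\cap\Omega\subset Q(\Omega)$, with equality if
the left hand side is nonempty.
\item If $b\in Q(\Omega)$ and $\Omega$ is a neighborhood of $b$ in
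$\Omega'$, then $b\in Q(\Omega')$.
\end{enumerate}
\end{lemma}
\begin{proof}
The inclusion in (1) is clear. Write $Q(\Omega)=\Omega\cap Q_A$ and
$Q(\Omega')=\Omega'\cap Q_{A'}$ as in Lemma \ref{lemma:generic}. If
$Q(\Omega')$ meets $\Omega$, then $Q_A$ meets $Q_{A'}$. Lemma
\ref{lemma:two-apartments} then gives $Q(\Omega)\subset Q_A\cap
A'\subset Q_{A'}$.

For (2) we may assume that $\Omega'\subset E$. Let $H\subset G$ be
generated by the root groups of those $\alpha$ such that
$\alpha(b)\in\ZZ$ and $\alpha\geq\alpha(b)$ on $\Omega$. By
(\ref{eq:initial}), $b\in Q(\Omega)$ if and only if $[\ini_b(v)]\in
H\cdot O$. Since $\Omega'$ is convex and agrees with $\Omega$ near $b$,
it defines the same group $H$.
\end{proof}

We say that a wall \emph{cuts} a polytope $\Omega$ in the same apartment
if $\Omega$ has points strictly on both sides of it. We then denote by
$\Omega^+$ and $\Omega^-$ the two closed halves, and by $\Omega^0$ their
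intersection. These are polytopes with fewer cells than $\Omega$. A
polytope which is cut by no wall is a cell. An integer valued function
$f$ on polytopes is \emph{additive} if for every cut
\begin{equation}
\label{eq:additive}
f(\Omega)+f(\Omega^0)=f(\Omega^+)+f(\Omega^-).
\end{equation}
For $b\in\bB$, set $f_b(\Omega)=1$ if $b\in Q(\Omega)$ and
$f_b(\Omega)=0$ otherwise.

\begin{lemma}
\label{lemma:additive}
The function $f_b$ is additive. Moreover, let $\Omega$ be a polytope of
maximal dimension containing $b$. If $b\in Q(C)$ for all chambers $C$
with $b\in C\subset\Omega$, then $b\in Q(\Omega)$.
\end{lemma}
\begin{proof}
Suppose that $Q(\Omega)$ meets $\Omega^0$. By Lemma
\ref{lemma:restriction}(1), the sets $Q(\Omega^\pm)$ and $Q(\Omega^0)$
are the intersections of $Q(\Omega)$ with $\Omega^\pm$ and $\Omega^0$, so
(\ref{eq:additive}) holds. Otherwise the convex set $Q(\Omega)$ lies
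strictly on one side of the wall, say in $\Omega^+$. Then
$Q(\Omega^+)=Q(\Omega)$. By Lemma \ref{lemma:restriction}(2), the
nonempty set $Q(\Omega^-)$ is contained in $\Omega^0$, so it equals
$Q(\Omega^0)$. Again (\ref{eq:additive}) holds.

The second statement follows by induction on the number of cells. If
$b\notin\Omega^0$, then $f_b(\Omega)$ is the value of $f_b$ on the half
containing $b$. If $b\in\Omega^0$, then the right hand side of
(\ref{eq:additive}) equals $2$, so $f_b(\Omega)=1$.
\end{proof}

\subsection{Sinks}
We call $b\in\bB$ a \emph{sink} if $b\in Q(C)$ for every chamber $C$
containing $b$.

\begin{lemma}
\label{lemma:sinks}
If an apartment $A$ contains a sink, then $Q_A$ is the set of all sinks
in $A$. The set of sinks is closed and convex.
\end{lemma}
\begin{proof}
Let $b\in A$ be a sink, and let $\Omega\subset A$ be a polytope which is
a neighborhood of $b$ in $A$. Then $b\in Q(\Omega)$ by Lemma
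\ref{lemma:additive}, so $b\in Q_A$ by Lemma \ref{lemma:restriction}(2).
Now let $b'\in Q_A$ and let $C$ be a chamber containing $b'$. Take an
apartment $A'$ containing $C$ and $b$. By what we have just proved, $b\in
Q_A\cap Q_{A'}$. Lemma \ref{lemma:two-apartments} gives $b'\in Q_{A'}$,
so $b'\in Q(C)$. Hence $b'$ is a sink.

Convexity follows from the first statement. To prove closedness,
subdivide the cells of $E$ by the hyperplanes $\{\chi-\chi'=k\}$, where
$\chi\neq\chi'$ are weights of $V$ and $k\in\ZZ$. This subdivision is
locally finite and invariant under $N(F)$, so it induces a subdivision of
$\bB$. Every $Q_A$ is a union of closed pieces of it, and hence so is the
set of sinks. Each point of $\bB$ has a neighborhood which meets only the
closed pieces containing that point, so any such union is closed.
\end{proof}

\subsection{The index count}
We will prove that sinks exist by integrating with respect to the Euler
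characteristic. For a constructible function $f$ on a complex
constructible set we write $\int f=\sum_k k\,\chi_c(f^{-1}(k))$, where
$\chi_c$ is the Euler characteristic with compact supports. This integral
satisfies Fubini's theorem for constructible maps (see \cite{Mac}).

For an integer $r\geq1$, let
$$E_r=\{a\in E\mid\alpha(a)\leq r\text{ for all roots }\alpha\},\qquad
\dD_r=G'(R_1)\cdot E_r.$$
The set $\dD_r$ is a union of chambers. It is convex, because it is the
fixed point set of the kernel of $G'(R_1)\to G'(R_1/t^r)$. Let $\cC_r$ be
the set of cells contained in $\dD_r$. It is a finite union of
$G'(R_1)$-orbits in the affine flag varieties of $G'$, so it is a complex
constructible set. Fix a chamber $\Delta\subset E$, and let
$\theta:\bB\to\Delta$ be the type map. This is the $G'(F)$-invariant
retraction onto $\Delta$, and it is an isometry on each chamber.

\begin{lemma}
\label{lemma:constructible}
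\begin{enumerate}
\item The map $\sigma\mapsto\theta(Q(\sigma))$ takes finitely many values
on $\cC_r$, and its fibers are constructible.
\item If $r$ is big enough, then $Q_A$ meets $\dD_r$ for every apartment
$A$ containing $o$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Omega\subset E$ be a polytope, and let $g$ vary in a bounded subset
of $G'(F)$. Decompose $v$ according to the characters of the connected
center of $G$. For each nonzero component $v'$, the valuation of $g\cdot
v'$ is bounded above and below. The difference of two weights with the
same restriction to the connected center is bounded on $\Omega$. So only
a fixed finite set of coefficients of $g\cdot v$ can contribute to
$\ini_a(g\cdot v)$ for $a\in\Omega$. The set $\Omega\cap Q(g)$ is
determined by which of these coefficients vanish and by which of their
partial sums define points of $O$. Hence it takes finitely many values,
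and it depends constructibly on the class of $g$ modulo a fixed
congruence subgroup.

If $\sigma\in\cC_r$, then $\theta(Q(\sigma))$ is the union of the sets
$\theta(\sigma)\cap Q(g)$ over all $g\in G'(F)$ with
$g\cdot\sigma=\theta(\sigma)$. As $\sigma$ varies in $\cC_r$ these
elements stay in a bounded set. So (1) follows from Chevalley's theorem
on constructible images.

For (2), let $\Gamma_r$ be the set of $g\in G'(R_1)$ such that $Q(g)\cap
E_r=\emptyset$. By the first paragraph, $\Gamma_r$ is the preimage of a
constructible subset of $G'(R_1/t^k)$ for some $k$. These sets decrease
with $r$, and their intersection is empty by Lemma \ref{lemma:Qg}. Since
$\CC$ is uncountable, a decreasing sequence of nonempty sets of this kind
has nonempty intersection (see \cite[\S2]{DL}). So $\Gamma_r$ is empty
for big $r$. This proves (2), because $G'(R_1)$ acts transitively on the
apartments through $o$.
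\end{proof}

Fix $r$ as in (2), and write $\dD=\dD_r$ and $\cC=\cC_r$. For a
constructible function $f:\cC\to\ZZ$ define
$$f^\circ(\tau)=\sum_{\sigma\subset\tau}(-1)^{\dim\tau-\dim\sigma}f(\sigma),
\qquad I(f)=\int_{\cC}f^\circ,$$
where $\sigma$ runs over the nonempty faces of the cell $\tau$. We call
$I(f)$ the \emph{index} of $f$. It is linear in $f$. The next proof uses
the partition of the cells which appears in the proof of the
Solomon--Tits theorem (see \cite{AB}).

\begin{lemma}
\label{lemma:index}
Let $f$ be an additive function on the polytopes contained in $\dD$,
whose restriction to $\cC$ is constructible. Suppose that there are a
chamber $C_0\subset\dD$ and an integer $k$ such that $f(\Omega)=k$
whenever $C_0\subset\Omega\subset\dD$. Then $I(f)=k$.
\end{lemma}
\begin{proof}
For any polytope $\Omega\subset\dD$ we have
\begin{equation}
\label{eq:moebius}
f(\Omega)=\sum_{\tau\subset\Omega}f^\circ(\tau).
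\end{equation}
Indeed, for cells this is M\"obius inversion, and both sides are
additive.

Given a cell $\tau$, let $p(\tau)$ be the unique chamber containing
$\tau$ which is nearest to $C_0$ in the gallery distance. A convex union
of cells which contains $C_0$ contains $\tau$ if and only if it contains
$p(\tau)$. In particular $p$ maps $\cC$ to itself. It has finite fibers.
It is constructible, because it is equivariant for the Iwahori subgroup
fixing $C_0$, and only finitely many orbits of this subgroup meet $\cC$.
For a chamber $C\subset\dD$ let $j(C)=\sum_{p(\tau)=C}f^\circ(\tau)$. By
Fubini's theorem, $I(f)=\int j$.

Let $\Omega_C\subset\dD$ be the smallest polytope containing $C_0$ and
$C$. Its chambers are those which lie on minimal galleries from $C_0$ to
$C$. By (\ref{eq:moebius}),
$$k=f(\Omega_C)=\sum_{C'\subset\Omega_C}j(C'),$$
where $C'$ runs over chambers. Taking $C=C_0$ gives $j(C_0)=k$. By
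induction on the gallery distance, $j(C)=0$ for all $C\neq C_0$. Hence
$I(f)=k$.
\end{proof}

\begin{lemma}
\label{lemma:existence}
There exists a sink in $\bB$.
\end{lemma}
\begin{proof}
We first claim that some $b\in\dD$ belongs to $Q(C)$ for all chambers $C$
with $b\in C\subset\dD$. Suppose not. Then each $b\in\dD$ lies in
$C_0\setminus Q(C_0)$ for some chamber $C_0\subset\dD$. By Lemma
\ref{lemma:restriction}(1), $f_b$ vanishes on all polytopes containing
$C_0$. So Lemmas \ref{lemma:additive}, \ref{lemma:constructible} and
\ref{lemma:index} give
$$I(f_b)=0\qquad\text{for all }b\in\dD.$$

For $a\in\Delta$, let $\dD(a)=\dD\cap\theta^{-1}(a)$. Sending a point to
the smallest cell containing it identifies $\dD(a)$ with the set of cells
of one type in $\cC$. Define $\phi_a:\cC\to\{0,1\}$ by $\phi_a(\sigma)=1$
if and only if $a\in\theta(Q(\sigma))$. The function $(b,\sigma)\mapsto
f_b(\sigma)$ is constructible on $\dD(a)\times\cC$, and each cell
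contains at most one point of $\dD(a)$. Hence
$\phi_a(\sigma)=\int_{b\in\dD(a)}f_b(\sigma)$, and by Fubini's theorem
\begin{equation}
\label{eq:zero}
I(\phi_a)=\int_{b\in\dD(a)}I(f_b)=0.
\end{equation}

Let $Q_1,\dots,Q_l\subset\Delta$ be the values of
$\sigma\mapsto\theta(Q(\sigma))$ on $\cC$. By Lemma \ref{lemma:generic}
they are nonempty closed convex polyhedra. Let $k_i$ be the index of the
characteristic function of the fiber over $Q_i$. Since (\ref{eq:zero})
holds for all $a\in\Delta$, we have
$$\sum_ik_i\mathbf 1_{Q_i}=0.$$
Restrict this identity to a compact cube which meets every $Q_i$, and
take Euler characteristics. A nonempty compact convex polyhedron has
Euler characteristic $1$, so $\sum k_i=0$. On the other hand, $\sum k_i$
is the index of the constant function $1$, which equals $1$ by Lemma
\ref{lemma:index}. This contradiction proves the claim.

Let $b$ be as in the claim, and let $C$ be any chamber of $\bB$
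containing $b$. Take an apartment $A$ containing $C$ and $o$. Then
$\Omega=A\cap\dD$ is a polytope of maximal dimension, and $b\in
Q(\Omega)$ by Lemma \ref{lemma:additive}. By the choice of $r$, the set
$Q_A$ meets $\Omega$. Lemma \ref{lemma:restriction}(1) gives
$Q(\Omega)=Q_A\cap\Omega$. So $b\in Q_A$, and therefore $b\in Q(C)$.
\end{proof}

\subsection{Proof of Lemma \ref{lemma:reduction}}
By Lemmas \ref{lemma:existence}, \ref{lemma:sinks} and \ref{lemma:Qg},
there is a sink of the form $b=g_0^{-1}\cdot a$, with $g_0\in G(F)$ and
$a\in E$ rational. Choose $n$ such that $na\in\Lambda$, and let $\bB_n$
be the building of $G(F_n)$. The Galois group $\Gamma$ of $F_n/F$ acts on
$\bB_n$ by isometries. Since the extension is tamely ramified, the fixed
point set of $\Gamma$ is $\bB$, by a theorem of Rousseau (see \cite{P}).

All the results of this section apply to $\bB_n$, and the set $Q_A$
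attached to an apartment of $\bB$ is the same in both buildings. Hence
the sinks of $\bB_n$ form a nonempty closed convex set. This set is
$\Gamma$-invariant. Indeed, an automorphism $\gamma$ of $\ov F/F$ fixes
$x$ and multiplies each $t^{e}$, with $e\in E$ rational, by an element of
$T(\CC)$, so (\ref{eq:Q}) gives $Q(\gamma(g))=Q(g)$. By the Bruhat--Tits
fixed point theorem, some sink $b'$ of $\bB_n$ is fixed by $\Gamma$, and
so lies in $\bB$.

Let $A$ be an apartment of $\bB$ containing $b$ and $b'$. Lemma
\ref{lemma:sinks} for $\bB$ gives $b\in Q_A$. The same lemma for $\bB_n$
shows that all points of $Q_A$ are sinks of $\bB_n$. So $b$ is a sink of
$\bB_n$.

Finally, let $g=t^ag_0\in G(F_n)$, so that $b=g^{-1}\cdot o$. For any
$h\in G(\CC)$, the apartment $(hg)^{-1}\cdot E$ of $\bB_n$ contains $b$.
Hence $o\in Q(hg)$, and by (\ref{eq:Q}) we have $hg\cdot x\in U(R_n)$.
Thus $g\cdot x$ extends to $t=0$, and its value there lies in
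$h^{-1}\cdot U$ for every $h\in G(\CC)$. In other words, $g\cdot x\in
W(R_n)$. This proves Lemma \ref{lemma:reduction}, and with it Theorem
\ref{thm:main}. \qed

\end{document}
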